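\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\Q}{\mathrm{Q}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\1}{\mathbf{1}}
\renewcommand{\d}{{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fc}{\mathfrak{c}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Exact lower tails and a law of the iterated logarithm\\
for the stochastic heat equation with Riesz noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

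\begin{abstract}
Let $u$ solve $\partial_tu=(\varkappa/2)\Delta u+u\dot F$ on $\R^d$, where
$\dot F$ is white in time and has spatial correlation $\|x\|^{-\alpha}$. For
every $d\ge1$ and every $\alpha\in(0,d\wedge2)$ we compute the large-time lower
tail of the KPZ height $\log u_t(x)$. Its large deviations have speed
$t^{1+\alpha}$ and an explicit rate. When $\alpha$ is below a threshold that
depends on $d$, the same formula holds all the way down to the scale
$t^{(2-\alpha)/(4+\alpha)}$ that Medina, Hwa, Kardar and Zhang predicted for
typical fluctuations. In that case we obtain a law of the iterated logarithm,
and the depth of the deepest valley in a large ball, both with explicit
constants. No integrable structure is used.
\end{abstract}

\section{Introduction}

This paper is about the large-time behavior of the parabolic Anderson model
$$
 \frac{\partial}{\partial t}u_t(x)=\frac\varkappa2(\Delta u_t)(x)
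 +u_t(x)\dot F_t(x)\qquad(t>0,\ x\in\R^d).\eqno(\textnormal{PAM})
$$
Here $\varkappa>0$, and $\dot F$ is a mean-zero Gaussian noise with
\begin{equation}
 \textnormal{Cov}\big(\dot F_t(x),\dot F_s(y)\big)
 =\delta_0(t-s)\,\|x-y\|^{-\alpha},\qquad 0<\alpha<d\wedge2 .
\end{equation}
For these $\alpha$ there is a unique It\^o solution \cite{Dalang}, and $\log u$
is the Hopf--Cole solution of the KPZ equation \cite{KPZ}.

Conus, Joseph, Khoshnevisan and Shiu \cite{CJKS} proved that, at a fixed time,
the peaks of $\log u_t$ within distance $R$ of the origin have height of order
\[
 \varkappa^{-\alpha/(4-\alpha)}(\log R)^{2/(4-\alpha)} .
\]
X.~Chen \cite{XChen} later found the constant. In \cite{CJKS}, $1/\varkappa$ is
read as time, and the two exponents are compared with those of KPZ theory. That
theory, however, concerns the limit $t\to\infty$. For slowly decaying
correlations, Medina, Hwa, Kardar and Zhang \cite{MHKZ} predicted that
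$\log u_t$ fluctuates by $t^\chi$ over distances $t^\zeta$, where
\begin{equation}
 \chi:=\frac{2-\alpha}{4+\alpha},\qquad \zeta:=\frac{3}{4+\alpha},
 \qquad\text{so that}\qquad \chi=2\zeta-1,\quad \alpha\zeta=1-2\chi .
\end{equation}
For bounded correlation functions with the same decay, Lacoin \cite{Lacoin}
showed that $\zeta$ is a lower bound for the wandering exponent of the
associated directed polymer.

We prove large-time laws of the kind found in \cite{CJKS,XChen}, with exact
constants. They concern the valleys of the solution. Let $\gamma$ denote the
Lyapunov exponent. Informally, our results are as follows.
\begin{enumerate}
\item For all admissible $d$ and $\alpha$, and with an explicit constant $\fc$,
\[
 \log\P\{\log u_t(x)\le\gamma t-s\}\sim
 -\fc\,\varkappa^{\alpha/2}\,(s/t^\chi)^{(4+\alpha)/2},
\]
in a range of $s$ that includes all deviations of order $t$.
\item If $\alpha$ is small, then this holds as soon as $s/t^\chi\to\infty$.
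\item If $\alpha$ is small, then the lower envelope of $\log u_t(x)-\gamma t$ is
\[
 -\fc^{-2/(4+\alpha)}\,\varkappa^{-\alpha/(4+\alpha)}\,t^\chi
 (\log\log t)^{2/(4+\alpha)} .
\]
A similar law holds for the spatial minimum, and it exhibits the correlation
length $t^\zeta$.
\end{enumerate}

As far as we know, the large-time results of this precision in the literature
are for exactly solvable models in one dimension. For space-time white noise
see Corwin and Ghosal \cite{CG}, Tsai \cite{Tsai}, and Das and Ghosal \cite{DG}.
For last passage percolation see \cite{BGHK,BBBK}. At fixed times, Hu and L\^e
\cite{HL} bounded the lower tail for colored noise, and Pu \cite{Pu} studied the
spatial minimum for white noise.

The constant $\fc$ solves an optimal fluctuation problem. For noise that is
white in space, that problem was solved by Kolokolov and Korshunov \cite{KK};
see also \cite{MKV}. Lin and Tsai \cite{LT} justified the computation in one
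dimension as $t\downarrow0$, when the noise is weak. Our self-similar optimizer
is the Riesz analogue of theirs. The difficulty at large times is that the
noise is strong: its short scales change $\log u_t$ by an amount of order $t$,
which can be far larger than $s$. We must show that they affect the answer only
through $\gamma$. To do so we average the free energies of many thin tubes, an
idea related to the disjoint strips of \cite{BGHK}. We then apply a sharp
inequality of W.-K.~Chen \cite{WChen} for convex functions of Gaussian vectors.

In order to reach the scale $t^\chi$ we also need a concentration bound on that
scale. It is proved by an induction on scales in which a constant factor is
gained at each step. This scheme is due to Basu, Sidoravicius and Sly
\cite{BSS}, and was simplified by Armstrong and Bou-Rabee \cite{AB}, in first
passage percolation. Our gain has a different source: the position of a polymer
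cannot be predicted both from the past of the noise and from its future.

We end with some notation. The letter $C$ denotes a finite constant that may
change from line to line. Relative entropy is written $\Ent(\cdot|\cdot)$, and
\emph{the entropy inequality} is
$\int h\,\d\nu\le\Ent(\nu|\nu')+\log\int\e^h\,\d\nu'$. For a positive random
variable $Y$ we set
\begin{equation}
 [Y]_p:=p^{-1}\log\E(Y^p)\quad(p\ne0),\qquad [Y]_0:=\E\log Y .
\end{equation}
We often use $(\sum y_k)^p\le\sum y_k^p$, valid for $y_k\ge0$ and $0<p\le1$.

\section{Main results}

The initial function $u_0$ is always nonrandom, measurable, bounded and
nonnegative. We call it \emph{flat} if $\inf u_0>0$, and \emph{localized} if it
has compact support and positive integral. Throughout, $u_0$ is of one of these
two types, and $x\in\R^d$ is fixed.

Define $B:=\sqrt\pi\,\Gamma(\frac1\alpha+\frac12)/\Gamma(\frac1\alpha)$ and
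\begin{equation}\label{eq:K}
 \cK:=\begin{cases}
 \dfrac{4}{4+\alpha}\Big(\dfrac{d}{4+\alpha}\Big)^{\alpha/2}\,
 \dfrac{\Gamma(\frac{d-\alpha}2)\,\Gamma(2+\frac\alpha2)}{\Gamma(\frac d2)}
 &\text{if }\alpha>d-4,\\[3ex]
 \dfrac{\Gamma(\frac d2)\,\Gamma(d-1-\alpha)}
 {\Gamma(\frac{d-\alpha}2)\,\Gamma(d-1-\frac\alpha2)}
 &\text{if }\alpha\le d-4 .
 \end{cases}
\end{equation}
Our constant is
\begin{equation}\label{eq:c}
 \fc:=\frac{4(2-\alpha)}{(4+\alpha)^2\,\cK}
 \left(\frac{2(2-\alpha)}{(4+\alpha)B^2}\right)^{\alpha/2}\times
 \begin{cases}1&\text{if $u_0$ is flat},\\
 2^{-\alpha}&\text{if $u_0$ is localized}.\end{cases}
\end{equation}

The first theorem covers every $\alpha$ for which (PAM) has a solution in the
sense of \cite{Dalang}.

\begin{theorem}\label{th:LD}
Let $d\ge1$ and $\alpha\in(0,d\wedge2)$. The limit
$\gamma:=\lim_{t\to\infty}t^{-1}\E\log u_t(x)$ exists, is finite, and depends
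only on $(d,\alpha,\varkappa)$. There exists $\beta=\beta(d,\alpha)<1$ such that,
as $t\to\infty$ and uniformly for $s\ge t^\beta$,
\begin{equation}\label{eq:tail}
 \log\P\{\log u_t(x)\le\gamma t-s\}
 =-(\fc+o(1))\,\frac{\varkappa^{\alpha/2}\,s^{(4+\alpha)/2}}{t^{(2-\alpha)/2}} .
\end{equation}
\end{theorem}

In particular, for every $z>0$,
\[
 \lim_{t\to\infty}t^{-(1+\alpha)}\log\P\{u_t(x)\le\e^{(\gamma-z)t}\}
 =-\fc\,\varkappa^{\alpha/2}z^{(4+\alpha)/2}.
\]
The right side of \eqref{eq:tail} diverges exactly when $s/t^\chi\to\infty$.
For small $\alpha$ the formula is valid in all of that range.

\begin{theorem}\label{th:MD}
For every $d\ge1$ there exists $\alpha_0=\alpha_0(d)\in(0,1)$ such that, if
$\alpha<\alpha_0$, then \eqref{eq:tail} holds whenever $t\to\infty$ and
$s/t^\chi\to\infty$.
\end{theorem}

\begin{corollary}\label{co:limit}
If $\alpha<\alpha_0$, then $\Var\log u_t(x)$ is of exact order $t^{2\chi}$ as
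$t\to\infty$, and the laws of $t^{-\chi}(\log u_t(x)-\gamma t)$, $t\ge1$, are
tight. Every limit point $\Xi$ as $t\to\infty$ satisfies
\[
 \log\P\{\Xi\le-\lambda\}\sim-\fc\,\varkappa^{\alpha/2}\lambda^{(4+\alpha)/2}
 \qquad(\lambda\to\infty).
\]
In particular, no limit point is Gaussian or Tracy--Widom.
\end{corollary}

Next comes the law of the iterated logarithm.

\begin{theorem}\label{th:LIL}
If $\alpha<\alpha_0$, then with probability one,
\[
 \liminf_{t\to\infty}\frac{\log u_t(x)-\gamma t}
 {t^\chi(\log\log t)^{2/(4+\alpha)}}
 =-\frac{\fc^{-2/(4+\alpha)}}{\varkappa^{\alpha/(4+\alpha)}} .
\]
\end{theorem}

The constants for localized and flat data differ by the factor
$2^{2\alpha/(4+\alpha)}$. Thus the sensitivity to the initial function that was
found in \cite{CJKS} can be seen at a single site, at arbitrarily late times.
Our last result describes the valleys in space.

\begin{theorem}\label{th:valley}
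If $\alpha<\alpha_0$, $u_0$ is flat, and $\theta>\zeta$, then as $t\to\infty$,
\[
 \frac{\inf_{\|y\|\le t^\theta}\log u_t(y)-\gamma t}{t^\chi(\log t)^{2/(4+\alpha)}}
 \longrightarrow
 -\frac{1}{\varkappa^{\alpha/(4+\alpha)}}
 \left(\frac{d(\theta-\zeta)}{\fc}\right)^{2/(4+\alpha)}
 \quad\text{in probability}.
\]
\end{theorem}

\begin{remark}
The number $\cK$ is the least Riesz energy of a probability measure with unit
second moment. For white noise on $\R$ its analogue is $3/(5\sqrt5)$. With that
value and $\alpha=\varkappa=1$, $t=2$, the localized case of \eqref{eq:tail}
becomes the law $\frac4{15\pi}s^{5/2}$ of \cite{LT}.\qed
\end{remark}

\begin{remark}
Our $\alpha_0$ is not explicit, and is not expected to be optimal; in dimension
one the predicted threshold is $1/2$ \cite{MHKZ}. The restriction
$\alpha<\alpha_0$ is used only to obtain the case $b=\chi$ of Proposition
\ref{pr:H}. We do not prove that the limit point in Corollary \ref{co:limit} is
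unique.\qed
\end{remark}

\section{A construction of the noise}

\subsection{Scales}

Fix a smooth radial function $g\ge0$, supported in $\{\|x\|\le1/2\}$, with
$\int g^2=1$. Let $W$ be white noise in the variables
$(r,y,\ell)\in\R\times\R^d\times(0,\infty)$. For $0\le\ell_0<\ell_1\le\infty$
put
\begin{align*}
 k_x(y,\ell)&:=\ell^{-(d+\alpha+1)/2}g\big((x-y)/\ell\big)\1_{(\ell_0,\ell_1)}(\ell),\\
 f_{\ell_0,\ell_1}(x)&:=\langle k_x,k_0\rangle
 =\int_{\ell_0}^{\ell_1}(g*g)(x/\ell)\,\ell^{-1-\alpha}\,\d\ell .
\end{align*}
Integrating $k_x$ against $W$ gives a noise that is white in time and has
spatial correlation $f_{\ell_0,\ell_1}\ge0$. We call it \emph{the noise
$(\ell_0,\ell_1)$}. There is a constant $A$ such that
$f_{0,\infty}(x)=A\|x\|^{-\alpha}$.

The field $u_{ct}(\sqrt{c\varkappa}\,x)$ solves (PAM) with viscosity $1$ and
correlation $c^{1-\alpha/2}\varkappa^{-\alpha/2}\|x\|^{-\alpha}$. We may
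therefore assume from now on that $\varkappa=1$ and that $\dot F$ is the noise
$(0,\infty)$. The rate in \eqref{eq:tail} then becomes
\begin{equation}
 J(t,s):=\frac{\fc\,s^{(4+\alpha)/2}}{A\,t^{(2-\alpha)/2}} .
\end{equation}

\subsection{Partition functions}

Let $I$ be a compact time interval. Let $\mathsf P$ be the law on $I$ either of
Brownian motion from a given point, or of a mixture of Brownian bridges. We
write $X^\circ$ for the path $X$ minus its starting point in the first case, and
for $X$ minus its chord in the second. When $\ell_0>0$, define
\[
 H(X):=\int_I\langle k_{X_r},\d W_r\rangle,\qquad
 M(\d X):=\e^{H(X)-|I|f_{\ell_0,\ell_1}(0)/2}\,\mathsf P(\d X).
\]
The $j$th moment of $M(1)$ is the expectation of
$\exp\sum_{i<i'}\int_If_{\ell_0,\ell_1}(X^i_r-X^{i'}_r)\,\d r$ over $j$
independent paths. It is bounded uniformly in $(\ell_0,\ell_1)$ because
$\alpha<d\wedge2$; see \cite{HLN}. So for bounded $h$, $M(h)$ is a martingale as
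$\ell_0\downarrow0$ that converges in every $L^j(\P)$. This defines $M$ for
$\ell_0=0$; see also \cite{COTX}.

We write $Z_I(x,y)$ for $M(1)$ when $\mathsf P$ is the bridge from $x$ to $y$,
and $Z_t:=Z_{[0,t]}(0,0)$. By the moment formula and Brownian scaling,
\begin{equation}\label{eq:short}
 \Var Z_t\le Ct^{1-\alpha/2}\qquad(0<t\le64).
\end{equation}
If $I$ is cut into subintervals, then $M(1)$ is the $\mathsf P$-average of the
product of their $Z$'s, evaluated along the path. With $p_t$ the heat kernel,
the Feynman--Kac formula for the noise $(0,\infty)$ reads
\begin{equation}\label{eq:FK}
 u_t(x)=\int u_r(y)\,p_{t-r}(x-y)\,Z_{[r,t]}(y,x)\,\d y\qquad(0\le r<t).
\end{equation}

The law of $W$ is invariant under time reversal. It is also invariant under
every \emph{shear} $(r,y,\ell)\mapsto(r,y+z_r,\ell)$, where $z$ is a
deterministic path; this symmetry is a basic tool in \cite{BCK}. Consequently
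$Z_I$ is a stationary field on $\R^{2d}$. Together with the Cameron--Martin
theorem for $X$, shear invariance also gives
\begin{equation}\label{eq:shear}
 M\big(\e^{l(X^\circ)}\big)\overset{\rm law}{=}
 \e^{\Var_{\mathsf P}l(X^\circ)/2}\,M(1)
\end{equation}
for every measurable linear functional $l$. Finally, let $v=v_r(y,\ell)$ be
square integrable and vanish for small $\ell$. Adding the drift $v$ to $W$
multiplies $M(\d X)$ by $\e^{v(X)}$, where
\begin{equation}
 v(X):=\int_I\langle v_r,k_{X_r}\rangle\,\d r .
\end{equation}
We write $\|v\|$ for the $L^2$-norm of $v$ in all three variables.

\subsection{Convexity}

\begin{lemma}[{\cite[Theorems 1 and 3]{WChen}}]\label{lem:Chen}
Let $G$ be a convex function of a Gaussian vector, with all exponential moments
finite. Then $\phi(p):=[\e^G]_p$ is convex on $\R$, and
\begin{equation}\label{eq:PV}
 \P\{G\le\E G-s\}\le\exp\left(-\frac{s^2}{2\Var G}\right)\qquad(s>0).
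\end{equation}
\end{lemma}

Inequality \eqref{eq:PV} sharpens one of Paouris and Valettas \cite{PV}. Since
$\phi'(0)=\frac12\Var G$, convexity gives
\begin{equation}\label{eq:var}
 \tfrac p2\Var G\le\phi(p)-\phi(0)\le\phi(2p)-\phi(p)\qquad(p>0).
\end{equation}
These facts extend to convex functionals of $W$ by conditioning on finitely many
coordinates. They apply to $\log M(h)$, for bounded $h\ge0$ with
$\mathsf P(h)>0$, and to sums and averages of such variables. For $q>0$ we have
$\phi(-q)\ge\phi(1)-(1+q)(\phi(2)-\phi(1))$. Hence the negative moments of
$M(h)$ are bounded uniformly in $\ell_0$. It follows that $\log M(h)$ converges
in every $L^j(\P)$ as $\ell_0\downarrow0$, together with its exponential
moments, and that the preceding facts remain valid for $\ell_0=0$.

\section{Moment estimates and localization}

In this section the noise $(\ell_0,\ell_1)$ is arbitrary. Constants depend only
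on $d$ unless we say otherwise.

\subsection{Fractional moments}

Put $\Phi_t(p):=[Z_t]_p$ for $p\in[0,1]$. Stationarity and Jensen's inequality
show that, for probability measures $\nu,\nu'$ on $\R^{2d}$,
\begin{equation}\label{eq:Jensen}
 \Phi_t(p)\le\Big[\int Z_{[0,t]}\,\d\nu\Big]_p
 \le\Big[\int Z_{[0,t]}\,\d(\nu*\nu')\Big]_p .
\end{equation}
The first inequality, applied conditionally, shows that $t\mapsto\Phi_t(p)$ is
superadditive. This function is nonpositive, and it is locally bounded by
\eqref{eq:short} and \eqref{eq:var}. Therefore
$\gamma(p):=\lim_{t\to\infty}\Phi_t(p)/t=\sup_t\Phi_t(p)/t$ is finite,
nondecreasing and convex. Define
\[
 \gamma:=\gamma(0),\qquad\Lambda(p):=\gamma(p)-\gamma\ge0,\qquad
 a(t):=\gamma t-\Phi_t(0)\ge0 .
\]
By convexity, $\Lambda(p)/p$ is nondecreasing. Part (b) of the next lemma is a
form of the fractional moment method of \cite{CV,Lacoin}.

\begin{lemma}\label{lem:frac}
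Let $0<\tau\le t$ and $p\in(0,1]$.
\begin{enumerate}
\item[(a)] If a probability measure $\nu$ is carried by a ball of radius $R$ in
$\R^{2d}$, then
\[
 \Big[\int Z_{[0,t]}\,\d\nu\Big]_p\le\Phi_{t+2\tau}(p)-2\Phi_\tau(0)+d+3R^2/\tau .
\]
This holds also for $p=0$.
\item[(b)] $t\gamma(p)\le\Phi_{t+2\tau}(p)-2\Phi_\tau(0)+Ct/(p\tau)$.
\item[(c)] $a(t)\le4a(t/64)+t\Lambda(p)+C/p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may center the ball at the origin. For a bridge from $0$ to $0$ of length
$t+2\tau$, the pair $(X_\tau,X_{t+\tau})$ has a law $N(0,\Sigma)$ with
$\Sigma\ge\tau/3$. Apply \eqref{eq:Jensen} conditionally to the two outer
intervals to see that
\[
 \Phi_{t+2\tau}(p)\ge2\Phi_\tau(0)+\Big[\int Z_{[0,t]}\,\d N(0,\Sigma)\Big]_p .
\]
A comparison of densities gives
$\nu*N(0,\Sigma/2)\le2^d\e^{3R^2/\tau}N(0,\Sigma)$. Now use the second
inequality in \eqref{eq:Jensen}.

(b) Tile $\R^d$ by cubes of side $\sqrt{t/p}$. Split $Z_{nt}$ according to the
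sequence of cubes that is visited at times $t,2t,\ldots,(n-1)t$. We apply (a) to
one interval at a time. A sequence of bridge probability $\pi$ then contributes
at most
\[
 \pi^p\exp\big(np\{\Phi_{t+2\tau}(p)-2\Phi_\tau(0)+Ct/(p\tau)\}\big)
\]
to $\E(Z_{nt}^p)$. Up to time $(n-1)t$, the bridge has density at most $n^{d/2}$
with respect to Brownian motion. Gaussian tails therefore give
$\sum\pi^p\le n^{d/2}C^n$. Let $n\to\infty$.

(c) Use (b) with $(62t/64,\,t/64,\,p/2)$ in place of $(t,\tau,p)$, and then
convexity. This yields
\[
 -2a(t/64)-C/p\le\Phi_t(p/2)-\gamma t\le\tfrac12\big(t\Lambda(p)-a(t)\big).
 \qedhere
\]
\end{proof}

Let $C_0:=2+4C$, with $C$ as in (c). We say that the noise has \emph{property
$\cP(V,\tau)$} if $V\tau\ge1$ and
\begin{equation}
 \Lambda(p)\le\tfrac12Vp\ \text{ for }p\le(V\tau)^{-1/2},\qquad
 a(t)\le C_0\sqrt{Vt}\ \text{ for }t\ge\tau .
\end{equation}
Thus $V$ bounds the effective variance per unit time, beyond time $\tau$. The
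property persists when $V$ or $\tau$ is increased. If its first half holds, then
(c) with $p=(Vt)^{-1/2}$ shows that for $t\ge64\tau$,
\begin{equation}\label{eq:rec}
 a(t/64)\le C_0\sqrt{Vt/64}\quad\Longrightarrow\quad
 a(t)\le\tfrac34C_0\sqrt{Vt}.
\end{equation}

\subsection{Adding larger scales}

\begin{lemma}\label{lem:add}
\textup{(a)} There exists $V_0=V_0(d,\alpha)$ such that every noise
$(\ell_0,\ell_1)$ has property $\cP(V_0,1)$.

\textup{(b)} There exist $C_1,C_2$, depending only on $d$, with the following
property. Let $0<\ell_0<\ell<\ell'\le\infty$. If the noise $(\ell_0,\ell)$ has
property $\cP(V,t)$, and
\begin{equation}\label{eq:addcond}
 \ell^{-\alpha}\le\alpha V,\qquad C_2\,\ell^{-2-\alpha}t^2\le\sqrt{Vt},
\end{equation}
then the noise $(\ell_0,\ell')$ has property $\cP(C_1V,t)$.
\end{lemma}

\begin{proof}
We begin with a criterion. Suppose that for some $\sigma\ge1$ and $c\in\R$,
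\begin{equation}\label{eq:crit}
 \Phi_r(0)\ge cr-C'\sigma\quad(t\le r\le64t),\qquad
 \Phi_{3t}(1/\sigma)\le3ct+C'\sigma .
\end{equation}
Lemma \ref{lem:frac}(b) gives
$ct-C'\sigma\le\gamma t\le t\gamma(1/\sigma)\le ct+C\sigma$, where $C=C(d,C')$.
Hence $\Lambda(p)\le C\sigma^2p/t$ for $p\le1/\sigma$, and $a\le C\sigma$ on
$[t,64t]$. By \eqref{eq:rec}, property $\cP(C\sigma^2/t,t)$ holds for a larger
$C=C(d,C')$.

Part (a) is the case $\sigma=t=1$, $c=0$, thanks to \eqref{eq:short} and
\eqref{eq:var}.

For (b), let primes refer to the noise $(\ell_0,\ell')$. Let $H''$ be the energy
of the noise $(\ell,\ell')$, and $\delta:=f_{\ell,\ell'}(0)\le V$. Jensen's
inequality gives $\Phi'_r(0)\ge\Phi_r(0)-\delta r/2$.

For an upper bound we compare $H''$ on $[0,r]$ with
\[
 Y(X):=\sqrt D\int_0^rX\cdot\d z+\sqrt{\delta r}\,\mathcal N,\qquad
 D:=C\ell^{-2-\alpha},
\]
where $z$ is an independent Brownian motion and $\mathcal N$ an independent
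standard normal. Because $g*g$ is smooth, $C$ can be chosen so that the
increments of $Y$ have larger variance than those of $H''$. Also
$\Var Y(X)\ge\Var H''(X)$. We claim that for $p\le1$,
\begin{equation}\label{eq:Kahane}
 \E\big[M(\e^{H''})^p\big]\le\E\big[M(\e^Y)^p\big].
\end{equation}
This follows from Kahane's interpolation \cite{Kahane}. Condition on $M$, and
suppose first that it has finite support. Let $\Delta$ be the covariance of $Y$
minus that of $H''$. The derivative along the interpolation is a positive
average of
\[
 p\Delta(X,X)+\tfrac{1-p}2\{\Delta(X,X)+\Delta(X',X')-2\Delta(X,X')\}\ge0 .
\]
For general $M$, sample paths independently from it, and use Fatou's lemma on
the left of \eqref{eq:Kahane} and Jensen's inequality on the right.

Given $z$, \eqref{eq:shear} applies to $\int X\cdot\d z$, whose variance is at
most $\int_0^r\|z\|^2$. By Jensen's inequality,
$\E\exp(\frac12pD\int_0^r\|z\|^2)\le(1-pDr^2)^{-d/2}$. Therefore
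\[
 \Phi'_r(p)+\delta r/2\le\Phi_r(p)+p\delta r/2+dDr^2
 \qquad\text{if }pDr^2\le\tfrac12 .
\]
For $C_2$ large, the primed noise thus satisfies \eqref{eq:crit} with
$\sigma=\sqrt{Vt}$, $c=\gamma-\delta/2$ and $C'=C'(d)$.
\end{proof}

\subsection{Localization}

For a path on $[0,t]$, let $\|X\|_*$ be the least constant such that
$\|X_r-X_{r'}\|\le\|X\|_*(|r-r'|/t)^{1/4}$ for all $r,r'$. For a path $z$ on
$[0,1]$, let $\mathcal E(z):=\frac12\int_0^1\|\dot z\|^2$. We set
$\mathcal E(z)=\infty$ unless $z$ is absolutely continuous, $z_0=0$ and, in the
case of bridges, $z_1=0$.

\begin{lemma}\label{lem:loc}
Let $I=[0,t]$ and $p\in(0,1]$.
\begin{enumerate}
\item[(a)] For all $\lambda>0$,
$\E\big[M\{\|X^\circ\|_*>\lambda\sqrt{t/p}\}^p\big]\le C\e^{-\lambda^2/C}\,\E[M(1)^p]$.
\item[(b)] Let $\Psi$ be bounded and continuous on $C([0,1];\R^d)$, and let
$\eta>0$. Put $\tilde X_r:=X^\circ_{rt}/\sqrt{st}$. Then for all $s>0$,
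\[
 \E\big[M(\e^{s\Psi(\tilde X)})^p\big]\le
 C(\Psi,\eta)\,\e^{ps\{\sup(\Psi-\mathcal E)+\eta\}}\,\E[M(1)^p].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $l(X^\circ)$ has variance at most $\varsigma^2$, then \eqref{eq:shear}
and the exponential Chebyshev inequality give
\[
 \E[M\{l(X^\circ)>y\}^p]\le\e^{-py^2/(2\varsigma^2)}\E[M(1)^p].
\]
On the event in (a), for some $j\ge0$, some coordinate of $X^\circ$ changes by
at least $C^{-1}2^{-j/4}\lambda\sqrt{t/p}$ over a dyadic interval of length
$2^{-j}t$. It remains to sum $2d\,2^j\exp(-\lambda^22^{j/2}/C)$ over $j$, for
$\lambda\ge1$.

(b) By (a), the paths with $\|\tilde X\|_*>\lambda$ contribute an acceptable
amount once $\lambda=\lambda(\Psi)$ is large. The other paths lie in a compact
set. We have $\mathcal E(z)=\sup_l\{l(z)-\frac12\Var l\}$, where $l$ ranges over
continuous linear functionals and the variance refers to the standard motion or
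bridge on $[0,1]$. So the compact set is covered by finitely many open sets, on
each of which
\[
 \Psi\le l-\tfrac12\Var l+\sup(\Psi-\mathcal E)+\eta
\]
for some $l$. Apply \eqref{eq:shear} to each $sl(\tilde X)$, which has variance
$s\Var l$.
\end{proof}

\section{Concentration on the scale $t^\chi$}

\subsection{A gain for noises of finite range}

\begin{proposition}\label{pr:gain}
There exists $K=K(d)\ge64$ with the following property. If $\ell_0>0$, the noise
$(\ell_0,\ell_1)$ has property $\cP(V,\tau)$, and $\ell_1^4\le V\tau^3$, then it
has property $\cP(0.96V,K\tau)$.
\end{proposition}

\begin{proof}
We multiply each $M$ by $\e^{-\gamma|I|}$, so that $\gamma=0$. Put
\[
 T:=K\tau,\qquad\sigma:=\sqrt{VT},\qquad L:=\sqrt{\sigma T},\qquad p:=m/\sigma .
\]
The constants $m\ge2$, $\epsilon$, $N$ and $K$ will be chosen in this order,
depending only on $d$. The symbol $o(1)$ refers to $K\to\infty$, and is uniform
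in the noise, $V$ and $\tau$. Note that $\sigma\ge\sqrt K$ and
$\ell_1\le K^{-3/4}L$. Also, for each fixed $\lambda>0$ and all large $K$,
\[
 \Lambda(\lambda/\sigma)\le V\lambda/(2\sigma),\qquad
 a(\lambda T)\le C_0\sqrt\lambda\,\sigma .
\]
By \eqref{eq:rec} and the monotonicity of $\Lambda(p)/p$, it suffices to prove
\begin{equation}\label{eq:goal}
 \Lambda(p)\le0.96\,Vp/2 .
\end{equation}

As in \cite{BKS}, we randomize the endpoints. Let $U$ be independent of $W$ and
uniform on the centered ball of radius $L$, and let $Z^U:=Z_{[0,T]}(U,U)$. Given
$(W,U)$, sample $X$ from the corresponding polymer measure $M/Z^U$. We write
$\P$ for the joint law, and define
\[
 \d\Q:=\frac{(Z^U)^p}{\E(Z_T^p)}\,\d\P .
\]
This density is bounded in $L^2(\P)$, since
\begin{equation}\label{eq:L2}
 \E[(\d\Q/\d\P)^2]\le\e^{2p\{T\Lambda(2p)+a(T)\}}\le\e^{2m(m+C_0)} .
\end{equation}

\medskip\noindent\emph{Step 1. Reduction to an entropy bound.}
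Let $\mathcal H$ be the relative entropy of the law of $W$ under $\Q$ with
respect to its law under $\P$. The density is proportional to $\e^{pG}$, where
$G:=p^{-1}\log\E[(Z^U)^p\,|\,W]$ is convex. Write $\phi(q):=[\e^G]_q$. Then
\[
 \mathcal H=p^2\phi'(p)\ge p\,(\phi(p)-\phi(0)).
\]
Lemma \ref{lem:frac}(a) gives $\phi(0)\le\E\log\E[Z^U|W]\le C\sigma$. Lemma
\ref{lem:frac}(b), for the times $0.98T$ and $0.01T$, gives
$\phi(p)=\Phi_T(p)\ge0.98\,T\Lambda(p)-C\sigma$. Here $C=C(d)$, and
$\sigma=VTp/m$. We can thus fix $m$ so large that \eqref{eq:goal} follows from
\begin{equation}\label{eq:goal2}
 \mathcal H\le0.93\,p^2VT/2 .
\end{equation}

Let $\mathcal F^+_r$ and $\mathcal F^-_r$ be generated by $W$ on $[0,r]$ and on
$[r,T]$, respectively. The Malliavin derivative of $G$ at time $r$ is
$\E_\Q[k_{X_r}|W]$. The Clark--Ocone formula and Girsanov's theorem, applied in
either direction of time, yield
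\begin{equation}\label{eq:CO}
 \mathcal H=\frac{p^2}2\E_\Q\|w^+\|^2=\frac{p^2}2\E_\Q\|w^-\|^2,\qquad
 w^\pm_r:=\E_\Q[k_{X_r}\,|\,\mathcal F^\pm_r].
\end{equation}
Both processes are nonnegative, and their norms are bounded because $\ell_0>0$.

\medskip\noindent\emph{Step 2. The effect of a predictable drift.}
Let $n:=T/N$, $t_i:=in$ and $I:=[t_{i-1},t_i]$. Let $v\ge0$ be an
$\mathcal F^+$-predictable drift that vanishes off $I$, with $\|v\|$ bounded.
Let $\omega\in[0,1]$ be any function of $(W,U,X)$. We claim that, uniformly in
$v$ and $\omega$,
\begin{equation}\label{eq:eff}
 2\E_\Q[\omega\,v(X)]\le Vn\,\E_\Q\omega+\E_\Q[\omega\|v\|^2]
 +o(1)\big(Vn+\E_\Q\|v\|^2\big).
\end{equation}

Fix $\eta\in(0,1)$, and let $\Q'$ be the probability measure proportional to
$(\omega+\eta)\Q$. Let $q:=\lambda/\sigma$, where $\lambda\ge1$. In this step
$C$ may depend on $(d,m,N,\eta)$, but not on $\lambda$. By \eqref{eq:L2}, the
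quantities $\Ent(\Q'|\Q)$, $\Ent(\Q'|\P)$ and $\E[(\d\Q'/\d\P)^2]$ are at most
$C$. By \eqref{eq:var}, $\E[(\log Z^U)^2]\le C\sigma^2$.

Let $\hat Z:=M(\e^{qv(X)})$ be the value of $Z^U$ after the drift $qv$ is added
to $W$. The entropy inequality, given $(W,U)$, shows that
\begin{equation}\label{eq:eff1}
 \E_{\Q'}\log\hat Z\ge\E_{\Q'}\log Z^U+q\E_{\Q'}v(X)-\Ent(\Q'|\Q)
 \ge q\E_{\Q'}v(X)-C\sigma .
\end{equation}

Let $\mathcal O$ be generated by $U$ and the noise off $I$, and define $S$ by
$\e^{qS}:=\E[(Z^U)^q\,|\,\mathcal O]$. The drift does not change $S$. By
Girsanov's theorem, both
\[
 \hat Z^q\exp\Big(-qS-q\int v\,\d W-\frac{q^2}2\|v\|^2\Big)
 \quad\text{and}\quad
 \exp\Big(\eta q\int v\,\d W-\frac{\eta^2q^2}2\|v\|^2\Big)
\]
have $\P$-mean one. We apply the entropy inequality to each, and eliminate the
stochastic integral. The result is
\begin{equation}\label{eq:eff2}
 \E_{\Q'}\log\hat Z\le\E_{\Q'}S+\tfrac q2(1+\eta)\E_{\Q'}\|v\|^2+C\sigma .
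\end{equation}

It remains to bound $S$. Write $Z^U=\int Z_I\,\d\nu$, where $\nu$ is a finite
$\mathcal O$-measurable measure, and tile $\R^{2d}$ by cubes $D$ of side $L$.
Apply Lemma \ref{lem:frac}(a) on each cube, for the times $n$ and $\eta n$.
Since $q\ge1/\sigma$, we get
\[
 S\le\tfrac q2(1+2\eta)Vn+C\sigma+\sigma\log\sum_D\nu(D)^{1/\sigma}.
\]
By \eqref{eq:Jensen} and Lemma \ref{lem:loc}(a),
\[
 \E\sum_D\nu(D)^{1/\sigma}\le\e^{a(n)/\sigma}
 \sum_D\E\big[M\{(X_{t_{i-1}},X_{t_i})\in D\}^{1/\sigma}\big]\le C .
\]
The entropy inequality now gives $\E_{\Q'}S\le\frac q2(1+2\eta)Vn+C\sigma$. We
combine this with \eqref{eq:eff1} and \eqref{eq:eff2}, and use
$\sigma/q=NVn/\lambda$, to find that
\[
 2\E_{\Q'}v(X)\le(1+2\eta+C/\lambda)Vn+(1+\eta)\E_{\Q'}\|v\|^2 .
\]
Multiply by $\E_\Q(\omega+\eta)$, and recall that $v(X)\ge0$. Taking $\eta$
small, then $\lambda$ large, and then $K$ large proves \eqref{eq:eff}.

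\medskip\noindent\emph{Step 3. The past and the future cannot both locate the path.}
Define
\[
 \pi_i^\pm:=\sup_{y\in\R^d}\Q\big\{\|X_{t_i}-y\|<\epsilon L\ \big|\
 \mathcal F^\pm_{t_i}\big\}.
\]
We claim that, with $C=C(d,m)$,
\begin{equation}\label{eq:predict}
 \E_\Q(\pi_i^++\pi_i^-)\le1+C\epsilon^{d/4}.
\end{equation}
Let $y^\pm$ be $\mathcal F^\pm_{t_i}$-measurable points, and let $\Omega$ be the
event that both lie within $\epsilon L$ of $X_{t_i}$. It is enough to show that
$\Q(\Omega)\le C\epsilon^{d/4}$.

Under $\P$, the points $y^+$ and $y^-$ are independent, and $X-U$ is independent
of $U$. Tile $\R^d$ by cubes $D$ of diameter $\epsilon L$, and let $D'$ be the
$\epsilon L$-neighborhood of $D$. Then $\P(\Omega,\,X_{t_i}\in D)$ is at most
$\epsilon^d$, and also at most $\P\{y^+\in D'\}\P\{y^-\in D'\}$. By the
Cauchy--Schwarz inequality,
\[
 \P(\Omega)\le\epsilon^{d/2}\sum_D\big(\P\{y^+\in D'\}\P\{y^-\in D'\}\big)^{1/2}
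 \le C\epsilon^{d/2}.
\]
Now \eqref{eq:predict} follows from \eqref{eq:L2}.

\medskip\noindent\emph{Step 4. Conclusion.}
For a set $\Omega$ of paths we have $M(\Omega)/Z^U\le(M(\Omega)/Z^U)^p$. So
Lemma \ref{lem:loc}(a) provides $\lambda_0=\lambda_0(d,\epsilon)$ such that the
event $\Omega_0:=\{\|X\|_*\le\lambda_0L\}$ has $\Q(\Omega_0^c)\le\epsilon^2$.
Choose $N\ge1/\epsilon$ with $\lambda_0N^{-1/4}\le\epsilon/4$, and take $K$ so
large that $\ell_1\le\epsilon L/2$.

Let $w$ be the restriction of $w^+$ to $I$. Cover the ball of radius
$(1+\lambda_0)L$ by disjoint cubes $D$ of diameter $\epsilon L/4$; their number
does not depend on $K$. Put
\[
 w^D_r(y,\ell):=w_r(y,\ell)\,\1\{\operatorname{dist}(y,D)\le\epsilon L/2\}.
\]
On $\Omega_0\cap\{X_{t_i}\in D\}$ we have $w(X)=w^D(X)$. This is where the
finite range of the noise is used. Since $w$ is $\mathcal F^+_{t_i}$-measurable,
\begin{equation}\label{eq:cut}
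 \E_\Q\Big[\sum_D\1\{X_{t_i}\in D\}\|w^D\|^2\ \Big|\ \mathcal F^+_{t_i}\Big]
 \le\pi_i^+\|w\|^2 .
\end{equation}

Let $\vartheta:=3/4$ if $\pi_i^+\le3/4$, and $\vartheta:=1$ otherwise. Then
$\pi_i^+\le\vartheta\le\frac34+\frac13\pi_i^+$. For each $D$ and each
$c\in\{3/4,1\}$, apply \eqref{eq:eff} with $v=w^D/c$ and with $\omega$ the
indicator of $\Omega_0\cap\{X_{t_i}\in D,\ \vartheta=c\}$. Multiply by $c$, sum,
and use \eqref{eq:cut}. Up to an error $o(1)(Vn+\E_\Q\|w\|^2)$, we obtain
\[
 2\E_\Q[w(X);\Omega_0]\le Vn\,\E_\Q\vartheta+\E_\Q\|w\|^2 .
\]
With $v=\epsilon w$ and $\omega=\1_{\Omega_0^c}$ we obtain, up to the same error,
\[
 2\E_\Q[w(X);\Omega_0^c]\le\epsilon Vn+\epsilon\E_\Q\|w\|^2 .
\]
But $\E_\Q w(X)=\E_\Q\|w\|^2$, by the definition of $w^+$. Hence for large $K$,
\[
 (1-2\epsilon)\,\E_\Q\|w\|^2\le
 \big(\tfrac34+\tfrac13\E_\Q\pi_i^++2\epsilon\big)Vn .
\]
By time reversal, the restriction of $w^-$ to $I$ obeys the same bound with
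$\pi^-_{i-1}$. Sum both bounds over $i$, and use \eqref{eq:CO} and
\eqref{eq:predict}:
\[
 (1-2\epsilon)\frac{4\mathcal H}{p^2}\le
 \Big(\frac{11}6+C\epsilon^{d/4}+5\epsilon\Big)VT .
\]
Since $11/6<1.86$, this implies \eqref{eq:goal2} when $\epsilon$ is small.
\end{proof}

\subsection{The induction}

\begin{proposition}\label{pr:H}
There exists $\alpha_0(d)\in(0,1)$ with the following property. Let $b=1/2$, or
let $\alpha<\alpha_0$ and $b=\chi$. Then there exists $C_3\ge1$ such that, with
$\sigma_t:=C_3t^b$, the noise $(0,\infty)$ satisfies
\begin{equation}\label{eq:H}
 a(t)\le C_0\sigma_t\quad\text{and}\quad t\Lambda(1/\sigma_t)\le\sigma_t
 \qquad\text{for all }t\ge1 .
\end{equation}
\end{proposition}

\begin{proof}
The case $b=1/2$ is Lemma \ref{lem:add}(a). For the other case, choose $j=j(d)$
with $C_1(0.96)^j\le1/2$. Then choose $\alpha_0$ so that $K^{j(1-2\chi)}\le2$
whenever $\alpha<\alpha_0$. Put
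\[
 t_n:=K^{jn},\qquad V_n:=\Theta\,t_n^{2\chi-1},
\]
where $\Theta\ge V_0\ge1$ is a large constant. Fix $\ell_0\in(0,1)$. We show by
induction that the noises $(\ell_0,t_n^\zeta)$ and $(\ell_0,\infty)$ have
property $\cP(V_n,t_n)$. For $n=0$ this is Lemma \ref{lem:add}(a).

Assume it for $n$, and let $\ell:=t_n^\zeta$. Then
$\ell^4=t_n^{2+2\chi}\le V_nt_n^3$. The product $V\tau^3$ increases with each
use of Proposition \ref{pr:gain}, so we may use it $j$ times. The noise
$(\ell_0,\ell)$ therefore has property $\cP((0.96)^jV_n,t_{n+1})$. Because
\[
 \ell^{-\alpha}=t_n^{2\chi-1}\quad\text{and}\quad
 \ell^{-2-\alpha}t_{n+1}^2=K^{2j}t_n^\chi,
\]
condition \eqref{eq:addcond} holds once $\Theta=\Theta(d,\alpha)$ is large.
Apply Lemma \ref{lem:add}(b) with $\ell'=t_{n+1}^\zeta$ and with $\ell'=\infty$.
Since $C_1(0.96)^jV_n\le V_n/2\le V_{n+1}$, the induction is complete.

Finally let $\ell_0\downarrow0$. Each $\Phi_t(p)$ converges. So does $\gamma$,
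because $|\gamma-\Phi_t(0)/t|\le C_0\sqrt{V_0/t}$ uniformly in $\ell_0$. Thus
the noise $(0,\infty)$ has property $\cP(V_n,t_n)$ for all $n$. It then has
property $\cP(2\Theta t^{2\chi-1},t)$ for all $t\ge1$, which implies
\eqref{eq:H}.
\end{proof}

\section{Riesz kernels and the optimal profile}

Consider the energy
$\iint(\frac12\|y-y'\|^2+\frac1\alpha\|y-y'\|^{-\alpha})\,\mu(\d y)\mu(\d y')$ of a
probability measure $\mu$. Its minimizers are known; see Frank and Matzke
\cite[Theorems 1 and 2]{FM}, where the earlier work of Caffarelli--V\'azquez and
Carrillo--Shu is also described. Up to translation and dilation, the minimizer
has density proportional to $(1-\|y\|^2)^{(2+\alpha-d)/2}$ on the unit ball if
$\alpha>d-4$. It is uniform on the unit sphere if $\alpha\le d-4$.

Let $\mu$ be this measure, centered and dilated to have second moment one. Let
$\xi,\xi'$ be independent with law $\mu$. The formulas of \cite{FM} give
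$\E\|\xi-\xi'\|^{-\alpha}=\cK$, with $\cK$ as in \eqref{eq:K}, and show that
$\Pi(y):=\E\|y-\xi\|^{-\alpha}$ is continuous. By optimizing over dilations, we
see that $\mu$ minimizes
$\E\|\xi-\xi'\|^{-\alpha}\cdot(\E\|\xi\|^2)^{\alpha/2}$. The first variation of
this product yields
\begin{equation}\label{eq:EL}
 \Pi(y)\ge\cK\Big(1+\frac\alpha4-\frac\alpha4\|y\|^2\Big)
 \qquad\text{for all }y\in\R^d .
\end{equation}

Next, note that $B=\int_0^1(z^{-\alpha}-1)^{-1/2}\,\d z$. Define $\rho_0$ on
$[0,1]$ by
\[
 \int_0^{\rho_0(r)}(z^{-\alpha}-1)^{-1/2}\,\d z=Br .
\]
Then $\dot\rho_0^2=B^2(\rho_0^{-\alpha}-1)$ and
$\ddot\rho_0=-\frac\alpha2B^2\rho_0^{-1-\alpha}$. Integrate the first identity,
and integrate the second against $\rho_0$. We find that
\[
 \int_0^1\rho_0^{-\alpha}=\frac2{2-\alpha},\qquad
 \int_0^1\dot\rho_0^2=\frac{\alpha B^2}{2-\alpha}.
\]
Let $c_*^2:=2(2-\alpha)/((4+\alpha)B^2)$, and set
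\[
 \rho(r):=\begin{cases}c_*\rho_0(r)&\text{if $u_0$ is flat},\\
 \frac12c_*\rho_0(2\min\{r,1-r\})&\text{if $u_0$ is localized}.\end{cases}
\]
This function is concave. Put $S_0:=\int_0^1\rho^{-\alpha}$ and
$q_0:=4/((4+\alpha)\cK S_0)$. In both cases,
\begin{equation}\label{eq:rho}
 \frac12\int_0^1\dot\rho^2=\frac\alpha{4+\alpha},\qquad
 \ddot\rho=-\frac{\alpha q_0\cK}2\rho^{-1-\alpha},\qquad
 \fc=\frac{8}{(4+\alpha)^2\cK S_0}=\frac{q_0^2\cK S_0}2 .
\end{equation}

Near $r=0$, $\rho(r)$ is of order $r^{2/(2+\alpha)}$. In view of this and of the
form of $\mu$, we can fix $\alpha'>\alpha$ such that
\begin{equation}\label{eq:alpha'}
 \int_0^1\rho^{-\alpha'}<\infty\quad\text{and}\quad
 \E\|\xi-\xi'\|^{-\alpha'}<\infty .
\end{equation}

\begin{lemma}\label{lem:super}
Let $\Psi(z):=-q_0\int_0^1\E\|z_r-\rho(r)\xi\|^{-\alpha}\,\d r$. Then
$\Psi(z)-\mathcal E(z)\le-1$ for every path $z$ with $z_0=0$ and, in the
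localized case, $z_1=0$.
\end{lemma}

\begin{proof}
Suppose that $\mathcal E(z)<\infty$. By \eqref{eq:EL} and \eqref{eq:rho},
\[
 \Psi(z)-\mathcal E(z)\le-1-\frac12\int_0^1\Big(\|\dot z\|^2
 +\frac{\ddot\rho}\rho\|z\|^2\Big)
 =-1-\frac12\int_0^1\Big\|\dot z-\frac{\dot\rho}\rho z\Big\|^2 .
\]
The last step is an integration by parts. The boundary term at $0$ vanishes
because $\dot\rho/\rho\le1/r$ and $\|z_r\|^2=o(r)$. The one at $1$ vanishes for
the same reason in the localized case, and because $\dot\rho(1)=0$ in the flat
case.
\end{proof}

\section{Proof of Theorems \ref{th:LD} and \ref{th:MD}}

From here on the noise is $(0,\infty)$, and constants may depend on
$(d,\alpha,u_0,x)$. We treat two regimes at once:
\begin{enumerate}
\item[(I)] $b=1/2$, $t\to\infty$ and $s\ge t^\beta$, where $\beta\in(3/4,1)$ is
chosen below;
\item[(II)] $\alpha<\alpha_0$, $b=\chi$, $t\to\infty$ and $s/t^\chi\to\infty$.
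\end{enumerate}
In both, $s/\sigma_t\to\infty$ and $J(t,s)\to\infty$. We write $R:=\sqrt{st}$.

Translate $x$ to the origin and reverse time on $[0,t]$. By \eqref{eq:FK},
\begin{equation}\label{eq:uM}
 \log u_t(x)=\log M(1)+O(\log 2t)\qquad(t\ge1),
\end{equation}
with a deterministic error bound. Here $\mathsf P$ is Brownian motion from $0$
if $u_0$ is flat. If $u_0$ is localized, it is a mixture of bridges from $0$ to
a fixed compact set. Split $M(1)$ according to the cube of side
$\sqrt{t\sigma_t}$ that contains $X_t$. Then \eqref{eq:Jensen}, Lemma
\ref{lem:frac}(a) and \eqref{eq:H} give
\begin{equation}\label{eq:Mmom}
 \gamma t-C\sigma_t\le[M(1)]_0\le[M(1)]_{1/\sigma_t}\le\gamma t+C\sigma_t .
\end{equation}
In particular, $\gamma$ is the limit in Theorem \ref{th:LD}.

\subsection{The upper bound}

\begin{proposition}\label{pr:upper}
In both regimes, uniformly over probability measures $\nu$ on the unit ball
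around $x$,
\[
 \P\Big\{\int\log u_t\,\d\nu\le\gamma t-s\Big\}\le\e^{-(1-o(1))J(t,s)} .
\]
\end{proposition}

\begin{proof}
First let $\mathsf P$ be Brownian motion from $0$ in the flat case, and the
bridge from $0$ to $0$ in the localized case. We will construct a convex
functional $G$ such that
\begin{gather}
 \log M(1)\ge G-\frac{\alpha s}{4+\alpha}-o(s),\qquad \E G\ge\gamma t-o(s),
 \label{eq:G1}\\
 \Var G\le(1+o(1))\,A\cK S_0\,tR^{-\alpha},\label{eq:G2}
\end{gather}
where all error terms are deterministic.

\medskip\noindent\emph{Step 1. Blocks.}
Let $\kappa:=2b-1+\alpha'(1+b)/2$. This number is positive, and it equals
$(\alpha'-\alpha)\zeta$ when $b=\chi$. We choose an integer $n\to\infty$ such
that $\tau:=t/n\ge1$ satisfies
\begin{equation}\label{eq:tau}
 n\tau^b=o(s)\quad\text{and}\quad\tau^\kappa=o(R^{\alpha'-\alpha}).
\end{equation}
In regime (II), any $n$ that grows slowly enough will do, since $t^\zeta=o(R)$.
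In regime (I), take $\tau\sim t^{3(1-\beta)}$. The first condition then holds.
Since $R\ge\sqrt t$, the second holds if $\beta$ is close enough to $1$. This
fixes $\beta$.

Cut $[0,t]$ into $n$ equal blocks. Then bisect the two extreme blocks
repeatedly, until the extreme blocks have length at most $R^{-4/(2-\alpha)}$.
This adds $O(\log R)$ blocks. Adjacent blocks have comparable lengths. Every
block, apart from the two extreme ones, is no longer than its distance from
$\{0,t\}$. With $\sigma_I:=\sigma_{|I|\vee1}$, we have
\begin{equation}\label{eq:sumsigma}
 \sum_I\sigma_I\le C(n\tau^b+\log R)=o(s).
\end{equation}

\medskip\noindent\emph{Step 2. Tubes.}
Let $w_I:=C\sqrt{\sigma_I|I|}$, with $C$ large. Let $Z^*_I(y,y')$ be the part of
$Z_I(y,y')$ that comes from paths that stay within $w_I$ of their chord. Its law
does not depend on $(y,y')$. We claim that
\begin{equation}\label{eq:tube}
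 \E\log Z_I^*\ge\gamma|I|-C\sigma_I,\qquad
 V_I:=\Var\log Z^*_I\le\begin{cases}C|I|^{2b}&\text{if }|I|\ge1,\\
 C|I|^{1-\alpha/2}&\text{if }|I|<1.\end{cases}
\end{equation}
If $|I|\ge1$, put $p=1/(2\sigma_I)$. Lemma \ref{lem:loc}(a) gives
$\E[(Z_I^*)^p]\ge\frac12\E[Z_I^p]$. By \eqref{eq:H}, both $[Z^*_I]_p$ and
$[Z^*_I]_{2p}$ are then within $C\sigma_I$ of $\gamma|I|$, and \eqref{eq:var}
proves the claim. If $|I|<1$, then $\E Z^*_I\ge\frac12$, and
$\Var Z_I^*\le\Var Z_I$ by the moment formula. Now use \eqref{eq:short}, and
\eqref{eq:var} with $p=1$.

It follows from \eqref{eq:tube} that every block satisfies
\begin{equation}\label{eq:Vw}
 V_I\,w_I^{\alpha'}\le C|I|\,\tau^\kappa .
\end{equation}

\medskip\noindent\emph{Step 3. A convex minorant.}
Denote the blocks by $I_j=[r_{j-1},r_j]$. Let $\pi$ be the law of the points
\[
 y_j:=R\rho(r_j/t)\,\xi+|I_j|^{1/2}\,U_j,
\]
where the $U_j$ are independent of $\xi$ and of each other, and uniform on the
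unit ball. At a pinned endpoint we take $y_j:=0$ instead. Define
\[
 G:=\sum_jG_j,\qquad G_j:=\int\log Z^*_{I_j}(y_{j-1},y_j)\,\d\pi .
\]
Let $\pi'$ be the law of $(X_{r_j})_j$ under $\mathsf P$. The entropy inequality
gives $\log M(1)\ge G-\Ent(\pi|\pi')$. Condition on $\xi$, and use the convexity
of entropy and the Gaussian density of $\pi'$. This shows that
\[
 \Ent(\pi|\pi')\le\sum_j\Big(\frac{R^2|\rho(r_j/t)-\rho(r_{j-1}/t)|^2}{2|I_j|}+C\Big)
 \le\frac s2\int_0^1\dot\rho^2+o(s).
\]
Together with \eqref{eq:rho}, \eqref{eq:sumsigma} and \eqref{eq:tube}, this
proves \eqref{eq:G1}.

\medskip\noindent\emph{Step 4. The variance.}
The $G_j$ are independent. The two extreme blocks contribute
$O(R^{-2})=o(tR^{-\alpha})$ to $\Var G$. Let $I=I_j$ be any other block. Let
$\bar\rho$ be the linear interpolation of $\rho(\cdot/t)$ between the $r_j$, and
let $\rho_I:=\min_I\bar\rho$. By concavity, $\rho_I\ge\frac12\rho(\cdot/t)$ on $I$.

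The variance of $G_j$ is the average, over two independent samples from $\pi$,
of the covariance of two variables $\log Z_I^*$. Let $\xi,\xi'$ belong to the two
samples, and fix a large number $\lambda$.

Suppose that $R\rho_I\|\xi-\xi'\|\ge\lambda w_I$. Then at each time $r\in I$ the
two tubes are at least $(1-C/\lambda)R\bar\rho(r)\|\xi-\xi'\|$ apart. When
$\ell_0>0$, the Malliavin derivative of $\log Z^*_I$ at time $r$ is an average
of $k_y$ over points $y$ of the tube. By the Clark--Ocone formula, the covariance
is thus at most
\[
 A\,(1-C/\lambda)^{-\alpha}R^{-\alpha}\|\xi-\xi'\|^{-\alpha}\int_I\bar\rho^{-\alpha}.
\]
This bound survives the limit $\ell_0\downarrow0$.

In the remaining case the covariance is at most $V_I$. By \eqref{eq:alpha'},
that case has probability at most $C(\lambda w_I/(R\rho_I))^{\alpha'}$.

We sum over the blocks, using \eqref{eq:Vw} and dominated convergence:
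\[
 \Var G\le\big((1-C/\lambda)^{-\alpha}+o(1)\big)A\cK S_0\,tR^{-\alpha}
 +C\lambda^{\alpha'}\tau^\kappa\,tR^{-\alpha'}\int_0^1\rho^{-\alpha'} .
\]
The last term is $o(tR^{-\alpha})$ by \eqref{eq:tau}. As $\lambda$ is arbitrary,
\eqref{eq:G2} follows.

\medskip\noindent\emph{Step 5. Conclusion.}
Apply \eqref{eq:FK} at each point of the unit ball around $x$. In the localized
case, also apply Jensen's inequality to the mixture of bridges. We see that
$\int\log u_t\,\d\nu$ is at least an average of translated or sheared copies of
$\log M(1)$, minus $O(\log t)$. The corresponding average of copies of $G$ is
convex, has mean $\E G$, and has variance at most $\Var G$. So \eqref{eq:PV}
bounds the probability in question by
\[
 \exp\left(-(1-o(1))\frac{(4s/(4+\alpha))^2}{2A\cK S_0\,tR^{-\alpha}}\right).
\]
By \eqref{eq:rho}, this is $\e^{-(1-o(1))J(t,s)}$.
\end{proof}

\subsection{The lower bound}

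The next result says that a single Gaussian coordinate of the noise can produce
the deviation.

\begin{proposition}\label{pr:lower}
For every $\eta>0$ there exists $\epsilon>0$ such that the following holds in
both regimes. There is a deterministic $v\ge0$, supported where
$\epsilon t\le r\le(1-\epsilon)t$ and $\|y-x\|\le R/\epsilon$, such that the
event $\Omega:=\{\int v\,\d W\le-\|v\|^2\}$ satisfies
\[
 \P(\Omega)=\e^{-(1+\eta+o(1))J(t,s)}\quad\text{and}\quad
 \P\{\log u_t(x)\le\gamma t-s\mid\Omega\}\to1 .
\]
\end{proposition}

\begin{proof}
We use the coordinates of \eqref{eq:uM}. For $\delta\in(0,1/2)$ define
\[
 \Psi_\delta(z):=-\frac{q_0}A\int_\delta^{1-\delta}
 \E f_{\delta,1/\delta}\big(z_r-\rho(r)\xi\big)\,\d r .
\]
These functions are nonpositive, bounded and uniformly continuous, and they
decrease to $\Psi$ as $\delta\downarrow0$. The sublevel sets of $\mathcal E$ are
compact. Hence Lemma \ref{lem:super} implies that
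$\lim_{\delta\downarrow0}\sup(\Psi_\delta-\mathcal E)\le-1$.

Define $c>1$ by $c^{(4+\alpha)/2}=1+\eta$, and choose $\delta$ with
$c\sup(\Psi_\delta-\mathcal E)<-1$. Put $s':=cs$ and $R':=\sqrt{s't}$. For
$\delta t\le r\le(1-\delta)t$ and $\delta R'<\ell<R'/\delta$, let
\[
 v_r(y,\ell):=\frac{q_0\,s'(R')^\alpha}{At}\int k_{R'\rho(r/t)z}(y,\ell)\,\mu(\d z),
\]
and let $v:=0$ elsewhere. This has the required support if $\epsilon$ is small.
By scaling and \eqref{eq:rho},
\[
 v(X)=-s'\Psi_\delta(X_{t\,\cdot}/R'),\qquad
 \tfrac12\|v\|^2\le J(t,s')=(1+\eta)J(t,s).
\]
In the localized case the chord of $X$ is bounded. Replacing $X$ by $X^\circ$
therefore changes $v(X)$ by $o(s)$. Apply Lemma \ref{lem:loc}(b) with
$p=1/\sigma_t$, then \eqref{eq:Mmom} and Chebyshev's inequality. Since
$s/\sigma_t\to\infty$, we find that after the drift $-v$ is added to $W$,
\begin{equation}\label{eq:shifted}
 \log u_t(x)\le\gamma t-s\quad\text{with probability tending to one}.
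\end{equation}
This remains true when $v$ is multiplied by a number larger than one. So we may
assume that $\frac12\|v\|^2=(1+\eta)J(t,s)$, which gives the value of
$\P(\Omega)$.

Write $\log u_t(x)=h(W^\perp,\mathcal N)$, where
$\mathcal N:=\int v\,\d W/\|v\|$ and $W^\perp$ is the independent remainder of
$W$. Because $v\ge0$, $h$ is nondecreasing in $\mathcal N$. Hence
\begin{align*}
 \P\{\log u_t(x)>\gamma t-s\mid\Omega\}
 &\le\P\{h(W^\perp,-\|v\|)>\gamma t-s\}\\
 &\le2\,\P\{h(W^\perp,\mathcal N-\|v\|)>\gamma t-s\},
\end{align*}
and this tends to zero by \eqref{eq:shifted}.
\end{proof}

Theorems \ref{th:LD} and \ref{th:MD} follow from Proposition \ref{pr:upper},
with $\nu=\delta_x$, and Proposition \ref{pr:lower}.

\begin{proof}[Proof of Corollary \ref{co:limit}]
By \eqref{eq:uM}, \eqref{eq:Mmom} and \eqref{eq:var}, the mean of
$\log u_t(x)$ is $\gamma t+O(t^\chi)$ and its variance is $O(t^{2\chi})$. This
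gives tightness. By Theorem \ref{th:MD}, for each large fixed $\lambda$, the
probability that $\log u_t(x)\le\gamma t-\lambda t^\chi$ stays away from zero as
$t\to\infty$. This gives the lower bound on the variance. The tail of $\Xi$
follows from Theorem \ref{th:MD} and the portmanteau theorem.
\end{proof}

\section{Proof of Theorems \ref{th:LIL} and \ref{th:valley}}

Throughout this section $\alpha<\alpha_0$. For $y>0$, let $s(t,y)$ be the
solution $s$ of $J(t,s)=y$. That is,
\[
 s(t,y)=(Ay/\fc)^{2/(4+\alpha)}\,t^\chi .
\]
The theorems assert that the relevant depths are $s(t,\log\log t)$ and
$s(t,d(\theta-\zeta)\log t)$.

\subsection{Deep valleys occur}

We use the following observation. Consider a sequence of finite families of
independent events $\Omega_k$, together with arbitrary events $E_k$. Then
\begin{equation}\label{eq:obs}
 \sum\P(\Omega_k)\to\infty\ \text{ and }\
 \frac{\sum\P(\Omega_k\setminus E_k)}{\sum\P(\Omega_k)}\to0
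 \quad\Longrightarrow\quad\P\Big(\bigcup E_k\Big)\to1 .
\end{equation}
Indeed, after division by $\sum\P(\Omega_k)$, the sum $\sum\1_{\Omega_k}$ tends
to $1$ in $L^2$, while $\sum\1_{\Omega_k\setminus E_k}$ tends to $0$ in $L^1$.

Fix $\eta\in(0,1)$. For Theorem \ref{th:LIL}, let $t_k:=k^k$ and
$s_k:=s(t_k,(1-\eta)\log\log t_k)$. Let $\Omega_k$ be the events of Proposition
\ref{pr:lower} for $(t_k,s_k)$. For large $k$ they depend on disjoint time
intervals, so they are independent. Also $\P(\Omega_k)=k^{-1+\eta^2+o(1)}$. Apply
\eqref{eq:obs} to $k_0\le k\le k_1$, and let $k_1\to\infty$. Since $k_0$ is
arbitrary, almost surely
\begin{equation}\label{eq:io}
 \log u_{t_k}(x)\le\gamma t_k-s_k\quad\text{infinitely often}.
\end{equation}

For Theorem \ref{th:valley} we may take $u_0\equiv1$, by \eqref{eq:FK}. Let
$s:=s(t,(1-\eta)d(\theta-\zeta)\log t)$, so that $R=t^{\zeta+o(1)}$. The ball of
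radius $t^\theta$ contains $t^{d(\theta-\zeta)+o(1)}$ points that are at least
$3R/\epsilon$ apart. Their events $\Omega$ are independent, and each has
probability $t^{-(1-\eta^2)d(\theta-\zeta)+o(1)}$. By \eqref{eq:obs},
\begin{equation}\label{eq:exists}
 \P\Big\{\inf_{\|y\|\le t^\theta}\log u_t(y)\le\gamma t-s\Big\}\to1 .
\end{equation}

\subsection{There are no deeper valleys}

Let $\nu_z$ be the uniform distribution on the unit ball around $z$. Define
\begin{align*}
 \bar h(r,z)&:=\int\log u_r\,\d\nu_z-\gamma r,\\
 Y_I(z,z')&:=\iint\log Z_I\,\d\nu_z\,\d\nu_{z'}-\gamma|I|,\\
 Y^*(r,z)&:=\int\inf_{r'\in[r+1,r+2],\ \|y'-z\|\le d}
 \log Z_{[r,r']}(y,y')\,\nu_z(\d y).
\end{align*}
By \eqref{eq:H}, \eqref{eq:var} and \eqref{eq:PV},
\begin{equation}\label{eq:Ytail}
 \P\{Y_I(z,z')\le-C\lambda|I|^\chi\}\le\e^{-\lambda^2}
 \qquad(\lambda\ge1,\ |I|\ge1).
\end{equation}

The solution of (PAM) that starts from a point mass is H\"older continuous, in
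every $L^j(\P)$, on compact subsets of $(0,\infty)\times\R^d$ \cite{CH}. Its
negative moments are locally bounded, so its logarithm is H\"older continuous in
the same sense. Kolmogorov's continuity theorem then shows that $Y^*(r,z)$ has
finite moments of all orders. Its law does not depend on $(r,z)$.

Let $1\le r_0<\cdots<r_m$ be times whose intervals $I_j=[r_{j-1},r_j]$ have
length at least one, and let $z_0,\ldots,z_m\in\R^d$. Iterate \eqref{eq:FK},
restrict the integrals to the unit balls around the $z_j$, and apply Jensen's
inequality. For all $t\in[r_m+1,r_m+2]$ and $\|y-z_m\|\le d$, we obtain
\begin{equation}\label{eq:chain}\begin{split}
 \log u_t(y)-\gamma t\ge{}&\bar h(r_0,z_0)+Y^*(r_m,z_m)-C(m+1)\log t\\
 &+\sum_{j=1}^m\Big(Y_{I_j}(z_{j-1},z_j)-\frac{\|z_j-z_{j-1}\|^2}{|I_j|}\Big).
\end{split}\end{equation}

\begin{proof}[Proof of Theorem \ref{th:LIL}]
Fix $\eta\in(0,1)$, and let $j_k:=\lfloor\eta\log_2k\rfloor$. Let $\mathcal T_k$
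be the set of multiples of $2^{k-j_k}$ in $[2^k,2^{k+1})$. It has at most
$k^\eta$ elements. By the Borel--Cantelli lemma, the following hold almost surely
for all large $k$.
\begin{enumerate}
\item[(i)] $\bar h(r,x)\ge-s(r,(1+3\eta)\log\log r)$ for every
$r\in\mathcal T_k$. Indeed, by Proposition \ref{pr:upper}, each of these fails
with probability at most $k^{-1-2\eta}$.
\item[(ii)] $Y_I(x,x)\ge-Cj|I|^\chi$ for every dyadic interval
$I\subset[2^k,2^{k+1}]$ of length $2^{k-j}$, where $j_k<j\le k$. This follows
from \eqref{eq:Ytail}, since $\sum_k\sum_{j>j_k}2^j\e^{-j^2}<\infty$.
\item[(iii)] $Y^*(r,x)\ge-r^{\chi/2}$ for every integer $r\ge2^k$.
\end{enumerate}
Given a large $t$, let $k$ satisfy $\lfloor t\rfloor-1\in[2^k,2^{k+1})$. Let
$r_0$ be the last point of $\mathcal T_k$ that does not exceed
$\lfloor t\rfloor-1$. Split $[r_0,\lfloor t\rfloor-1]$ into dyadic intervals of
distinct lengths, and use \eqref{eq:chain} with every $z_j=x$. This gives
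\[
 \log u_t(x)-\gamma t\ge-s\big(t,(1+3\eta)\log\log t\big)-o(t^\chi).
\]
Combine this with \eqref{eq:io}, and let $\eta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:valley}]
Again take $u_0\equiv1$. Fix $\eta\in(0,\chi)$, and put $r_0:=t-t^{1-\eta}$ and
$r_1:=t-1$. Given $\|y\|\le t^\theta$, let $z_0$ and $z_1$ be the points of
$t^{\zeta-\eta}\Z^d$ and of $\Z^d$ that are nearest to $y$. Then
\[
 \|z_1-z_0\|^2/(r_1-r_0)\le Ct^{\chi-\eta}.
\]
There are only polynomially many pairs $(z_0,z_1)$. By \eqref{eq:Ytail} with
$\lambda=\log t$, and by the moment bounds for $Y^*$, all the corresponding
variables $Y_{[r_0,r_1]}(z_0,z_1)$ and $Y^*(r_1,z_1)$ exceed $-t^\chi$ with
probability tending to one.

The point $z_0$ takes at most $Ct^{d(\theta-\zeta+\eta)}$ values. By
stationarity and Proposition \ref{pr:upper}, with probability tending to one all
of them satisfy
\[
 \bar h(r_0,z_0)\ge-s\big(t,d(\theta-\zeta+2\eta)\log t\big).
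\]
On these events, \eqref{eq:chain} yields
\[
 \inf_{\|y\|\le t^\theta}\log u_t(y)-\gamma t\ge
 -s\big(t,d(\theta-\zeta+2\eta)\log t\big)-Ct^\chi .
\]
Combine this with \eqref{eq:exists}, and let $\eta\downarrow0$.
\end{proof}

\end{document}
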